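\documentclass[twoside,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}

\newcommand{\proj}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Yt}{\widetilde{Y}}
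\newcommand{\hilbf}{\underline{Hilb}}
\newcommand{\coh}{\underline{Coh}}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}

\title[Quotient Structures without Projectivity]{On Global Quotient Structures and Finite Flat Covers in the Absence of Projectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth complete variety whose Hilbert functor has an open subspace of finite type without the resolution property, and whose stack of coherent sheaves has an open substack of finite type which is not a quotient stack. We also construct a proper Deligne-Mumford quotient stack with no finite flat cover by an algebraic space, an Azumaya algebra on a proper scheme which no finite flat cover splits, and a proper scheme whose stack of stable maps has a proper connected component which is not a quotient stack.
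\end{abstract}
\maketitle

\section{Introduction}
We work over $\CC$.

By a \emph{quotient stack} we mean a stack $[M/G]$, with $M$ an algebraic space of finite type and $G$ a linear algebraic group. A stack of finite type has the \emph{resolution property} if each of its coherent sheaves receives a surjection from a vector bundle. A \emph{finite flat cover} is a finite flat surjective morphism.

Much of what is known about the global structure of moduli stacks rests on the following three results.
\begin{enumerate}
\item[(a)] For a projective scheme $X$, the connected components of the Hilbert functor $\hilbf(X)$ embed in Grassmannians \cite{Gr}, so they have the resolution property. Every open substack of finite type of the stack $\coh(X)$ of coherent sheaves is a quotient stack (see the proof of \cite{LMB}, Th\'eor\`eme 4.6.2.1). For Hilbert functors of stacks, see \cite{OS}.
\item[(b)] A separated Deligne-Mumford quotient stack with quasi-projective coarse moduli space has a finite flat cover by a scheme. This is due to Kresch and Vistoli (\cite{KV}, Section 2).
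\item[(c)] Let $\X=[M/G]$ be a proper Deligne-Mumford stack, with $M$ quasi-projective and with projective coarse moduli space. Then the stack $\K_{g,n}(\X,d)$ of twisted stable maps is a quotient stack. This is due to Abramovich, Graber, Olsson and Tseng \cite{AGOT}, who deduce it from the stack version of (a).
\end{enumerate}
The proofs use an ample line bundle, but the resolution property, the quotient structure and the existence of a finite flat cover make sense without one. It is therefore natural to ask whether these are general properties of moduli problems, or consequences of projectivity. For (b), the question is whether quotient stacks can be characterized by covers, since a stack with a finite flat cover by a scheme is always a quotient stack (\cite{EHKV}, Theorem 2.8).

We show that all three results fail when ``projective'' is replaced by ``proper''. The first fails even for smooth varieties, although these have the resolution property themselves. Recall that for proper $X$ the functor $\hilbf(X)$ is a separated algebraic space \cite{Ar} and $\coh(X)$ is an algebraic stack \cite{Li}, both locally of finite type.

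\begin{theorem}\label{main}
There is a smooth complete rational variety $X$ of dimension $10$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] Some open subspace of finite type of $\hilbf(X)$ does not have the resolution property.
\item[{\rm (ii)}] Some open substack of finite type of $\coh(X)$ is not a quotient stack.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{noemb}
The subspace in Theorem \ref{main} {\rm (i)} has no immersion into a stack $[\mathcal{P}/G]$, where $\mathcal{P}$ is a smooth quasi-projective scheme and $G$ is a linear algebraic group.
\end{corollary}

Thus the embedding on which the method of \cite{AGOT} depends need not exist for a smooth proper target. Our second result concerns covers.

\begin{theorem}\label{covers}
There are a reduced connected proper scheme $X$ of dimension $3$, a line bundle $\sL$ on $X$, and an Azumaya algebra $\cA$ of rank $4$ on $X$, such that the following hold for every finite flat cover $f:Z\to X$.
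\begin{enumerate}
\item[{\rm (i)}] The line bundle $f^*\sL$ has no $m$-th root for any $m\geq 2$.
\item[{\rm (ii)}] The algebra $f^*\cA$ is not the endomorphism algebra of a vector bundle.
\end{enumerate}
\end{theorem}

The scheme $Z$ may be nonreduced. This is the main difficulty, since the discriminant of a nonreduced cover can vanish identically and then gives no information. Part (i) should be compared with the covers of Bloch and Gieseker \cite{BG}, which extract roots of line bundles on projective varieties.

\begin{corollary}\label{stackcovers}
There is a proper Deligne-Mumford stack of the form $[M/\G_m]$, with $M$ a scheme, which has no finite flat cover by an algebraic space. It can be chosen to have trivial stabilizers on a dense open substack.
\end{corollary}

So the converse of (\cite{EHKV}, Theorem 2.8) is false for separated Deligne-Mumford stacks. Finally, for a proper scheme $X$ write $\K_{g,n}(X)$ for the stack of all $n$-pointed genus $g$ stable maps to $X$. Without a polarization its connected components need not be of finite type. The next result shows that this is not the only obstacle to (c).

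\begin{theorem}\label{maps}
There is a reduced connected proper scheme $X$ of dimension $4$ such that $\K_{1,0}(X)$ has a connected component which is a proper Deligne-Mumford stack and is not a quotient stack.
\end{theorem}

The schemes in Theorems \ref{covers} and \ref{maps} are reducible. We do not decide whether Corollary \ref{stackcovers} holds for some smooth stack, or Theorem \ref{maps} for some smooth target.

We comment on earlier work. Hironaka's threefolds (\cite{H2}, Appendix B) show that the Hilbert functor of a smooth complete variety need not be a scheme, and we use a five-dimensional version of his construction. Kresch \cite{Kr} showed that the stack of prestable curves has open substacks of finite type which are not quotient stacks; that stack is not separated. For the general problems on the resolution property and on quotient presentations of separated stacks, see \cite{To}, \cite{EHKV} and (\cite{AHL}, Question 2.1). Our examples are in particular counterexamples to these, but our subject is the three constructions (a)--(c).

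All the proofs use one inequality for vector bundles on a certain smooth complete threefold. Applying Bogomolov's inequality to the factors of a Harder-Narasimhan filtration and summing with the help of the Hodge index theorem is a standard technique (see \cite{HL}, Section 7.3, and \cite{La}). Voisin \cite{Vo} used an argument of this kind to control the vector bundles on general complex tori, and Payne \cite{Pa} used the vanishing of Chern classes to study toric vector bundles on non-projective toric varieties.

Section \ref{ineq} contains the inequality. Theorem \ref{main} and Corollary \ref{noemb} are proved in Section \ref{pfmain}. Section \ref{pfcovers} treats finite flat covers, and Section \ref{pfmaps} treats stable maps.

\section{Vector bundles on a complete threefold}\label{ineq}

\subsection{Construction}\label{constr}
Let $p_1,\dots,p_{27}\in\proj^3$ be the points of the reduced complete intersection $x_0^3=x_1^3=x_2^3=x_3^3$. Let $p_1',\dots,p_{27}'$ be their images under a general element of $PGL_4$. For $i\neq j$ the points $p_i,p_j,p_i',p_j'$ are not coplanar, so the lines $L_i=\overline{p_ip_i'}$ are pairwise disjoint.

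Blow up the $54$ points. The strict transform of each $L_i$ has normal bundle $\sO(-1)^{\oplus2}$. Blow up these $27$ curves, and call the resulting smooth projective threefold $\Yt$. The exceptional divisor $D_i$ over the strict transform of $L_i$ is $\proj^1\times\proj^1$, with normal bundle $\sO(-1,-1)$. Let $\gamma_i$ be the class of the ruling of $D_i$ whose members map isomorphically onto $L_i$.

\begin{lemma}\label{flop}
There are a smooth complete variety $Y$ and a morphism $\pi:\Yt\to Y$ which is the blow-up of $27$ disjoint smooth rational curves with normal bundle $\sO(-1)^{\oplus 2}$, and whose nontrivial fibers are the members of the rulings $\gamma_i$.
\end{lemma}
\begin{proof}
First carry out the blow-ups for a single index $i$. The result is toric. If $\proj^3$ has ray generators $e_1,\dots,e_4$ with sum zero, the two points contribute the rays $-e_3,-e_4$, and the line contributes the ray $e_1+e_2=(-e_3)+(-e_4)$. This fan is also the star subdivision of a smooth fan along the cone spanned by $-e_3$ and $-e_4$. This gives the required contraction of $D_i$.

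Now $\Yt$ is covered by the preimages of the open sets $\proj^3\setminus\bigcup_{j\neq i}L_j$. The contractions just described are isomorphisms on the overlaps, so they glue to a proper surjection $\pi$ onto a smooth scheme $Y$. Since $\Yt$ is proper, $Y$ is separated and proper.
\end{proof}

Note that $Y$ contains $\proj^3\setminus\bigcup L_i$ as an open subset. The goal of this section is the following result, in which no stability is assumed.

\begin{proposition}\label{key}
There is a smooth connected projective surface $S$ with a finite morphism $\nu:S\to Y$ such that
$$\int_S\nu^*\ch_2(\F)\leq 0$$
for every vector bundle $\F$ on $Y$, with equality only if $\F$ is trivial.
\end{proposition}

\subsection{Choice of a polarization}
Put $\gamma=\gamma_1+\dots+\gamma_{27}$. For a divisor class $A$ on $\Yt$, define a quadratic form on $N^1(\Yt)_{\mathbb R}$ by
$$Q_A(x)=2(x\cdot A^2)(x\cdot\gamma)-(A\cdot\gamma)(x^2\cdot A).$$

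\begin{lemma}\label{lorentz}
Let $(\ ,\ )$ be a real symmetric bilinear form of signature $(1,k)$ with $k\geq1$. Let $u,v$ be vectors such that $(u,u)$, $(v,v)$ and $(u,v)$ are positive. Then the form $2(x,u)(x,v)-(u,v)(x,x)$ is positive definite.
\end{lemma}
\begin{proof}
Choose a plane containing $u$ and $v$. It has signature $(1,1)$, and its orthogonal complement is negative definite. These two subspaces are also orthogonal for the new form, which is positive definite on the complement. On the plane, choose coordinates $(s,t)$ with $(x,x)=2st$ in which $u=(u_1,u_2)$ and $v=(v_1,v_2)$ have positive entries. The new form is then $2u_2v_2s^2+2u_1v_1t^2$.
\end{proof}

\begin{lemma}\label{polar}
There is a very ample class $A$ on $\Yt$ for which $Q_A$ is positive definite.
\end{lemma}
\begin{proof}
Let $H$, $E_i$, $E_i'$ be the pullbacks to $\Yt$ of the hyperplane class and of the exceptional divisors over $p_i$, $p_i'$. Together with the $D_i$ they form a basis of $N^1(\Yt)_{\mathbb R}$. Each of the two sets of $27$ points is cut out by cubics, so
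$$A_0=\Big(3H-\sum E_i\Big)+\Big(3H-\sum E_i'\Big)$$
is nef. It has degree $4$ on the strict transform of each $L_i$. The basis above is orthogonal for the form $(x,y)=x\cdot y\cdot A_0$, and
$$(H,H)=6,\qquad (E_i,E_i)=(E_i',E_i')=-1,\qquad (D_i,D_i)=-4.$$
The degrees of $H,E_i,E_i',D_i$ on $\gamma_i$ are $1,1,1,-1$, and the other basis elements have degree zero on $\gamma_i$. Hence $x\cdot\gamma=(x,v)$ for all $x$, where
$$v=\tfrac92H-\sum\big(E_i+E_i'-\tfrac14D_i\big).$$
We compute
$$(A_0,A_0)=162,\qquad (A_0,v)=108,\qquad (v,v)=\tfrac{243}{2}-27\cdot\tfrac94=\tfrac{243}{4}.$$
By Lemma \ref{lorentz} with $u=A_0$, the form $Q_{A_0}$ is positive definite. This is an open condition on the class, and it is unchanged by scaling. Since $A_0$ is a limit of ample rational classes, the Lemma follows.
\end{proof}

\subsection{Proof of \ref{key}}
We use two known results about slope semistability with respect to an ample class $A$ on a smooth projective threefold.
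\begin{enumerate}
\item[(B)] If $\cG$ is a semistable torsion-free sheaf of rank $r$, then $2r\ch_2(\cG)\cdot A\leq c_1(\cG)^2\cdot A$. This is Bogomolov's inequality (\cite{HL}, Theorem 7.3.1).
\item[(F)] A semistable vector bundle with $c_1\cdot A^2=0$ and $\ch_2\cdot A=0$ is a successive extension of stable bundles with vanishing Chern classes (\cite{Si}, Theorem 2). Such stable bundles come from unitary representations of the fundamental group \cite{MR}.
\end{enumerate}

Take $A$ as in Lemma \ref{polar}, and let $S\in|A|$ be general. Each $S\cap D_i$ is an irreducible ample curve on $D_i$, so $\nu=\pi|_S$ is finite. Let $\F$ be a vector bundle on $Y$ and put $\E=\pi^*\F$. The integral in the Proposition is $\ch_2(\E)\cdot A$.

Let $0=\E_0\subset\E_1\subset\dots\subset\E_k=\E$ be the Harder-Narasimhan filtration with respect to $A$. Let $r_j$ be the rank of $\E_j/\E_{j-1}$, and put
$$\xi_j=c_1(\E_j/\E_{j-1})/r_j,\qquad \mu_j=\xi_j\cdot A^2,\qquad b_j=c_1(\E_j)\cdot\gamma.$$
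Thus $\mu_1>\dots>\mu_k$.

The bundle $\E$ is trivial on every member of each ruling $\gamma_i$, so $b_0=b_k=0$. We claim that $b_j\leq0$ for all $j$. Since $\E/\E_j$ is torsion-free, the map $\det\E_j\to\bigwedge^{\operatorname{rk}\E_j}\E$ vanishes only in codimension at least two. It is therefore nonzero on a general member of the ruling $\gamma_i$ of the divisor $D_i$. A line bundle on $\proj^1$ with a nonzero map to a trivial bundle has degree at most zero, which proves the claim. Summation by parts now gives
$$\sum_{j=1}^k r_j\mu_j(\xi_j\cdot\gamma)=\sum_{j=1}^k\mu_j(b_j-b_{j-1})=\sum_{j=1}^{k-1}(\mu_j-\mu_{j+1})b_j\leq0.$$
Combining this with (B) for the sheaves $\E_j/\E_{j-1}$, we obtain
$$0\leq\sum_j r_jQ_A(\xi_j)\leq-(A\cdot\gamma)\sum_jr_j(\xi_j^2\cdot A)\leq-2(A\cdot\gamma)\big(\ch_2(\E)\cdot A\big).$$
As $A\cdot\gamma>0$, this proves the inequality.

Suppose that $\ch_2(\E)\cdot A=0$. Then every $\xi_j$ is zero, so $\E$ is semistable and $c_1(\E)$ is numerically trivial. The threefold $\Yt$ is simply connected and $H^1(\Yt,\sO)=0$, so $\E$ is trivial by (F). Hence $\F=\pi_*\E$ is trivial. \qed

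\section{Proof of \ref{main} and \ref{noemb}}\label{pfmain}

The argument has two steps. We first find a subscheme $Z$ of a smooth complete variety which can be deformed into the disjoint union of itself and a further subscheme $Z'$. We then multiply by $Y$ and let $Z'$ move along $Y$. Since $Z'$ can be absorbed into $Z$, the Chern classes of bundles on the Hilbert functor do not detect this motion. By Proposition \ref{key}, neither do the bundles.

\subsection{A Hironaka fivefold}\label{hironaka}
In a hyperplane of $\proj^5$, choose a plane $F_1$ and a smooth quadric surface $F_2$ which meet transversally in two points $P_1,P_2$. Over $\proj^5\setminus\{P_2\}$, blow up $F_1$ and then the strict transform of $F_2$. Over $\proj^5\setminus\{P_1\}$, use the opposite order. The two results glue to a smooth complete rational variety $V$. The fiber of $V\to\proj^5$ over a point of $F_i\setminus\{P_1,P_2\}$ is a plane. Let $\Gamma_i$ be a line in such a fiber.

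\begin{lemma}\label{degen}
Let $\{i,j\}=\{1,2\}$. There is a subvariety $\Pi_i\simeq\proj^2$ of $V$ with the following property. The curve $\Gamma_i$ has a flat degeneration in $V$ to a union $\ell_i\cup\Gamma_j'$, where $\ell_i$ is a line in $\Pi_i$, the curve $\Gamma_j'$ is a deformation of $\Gamma_j$, and $\ell_i\cap\Gamma_j'$ is a reduced point.
\end{lemma}
\begin{proof}
We work over $\proj^5\setminus\{P_j\}$. The exceptional divisor $N$ of the blow-up of $F_i$ is a $\proj^2$-bundle over $F_i\setminus\{P_j\}$. The strict transform $\widetilde F_j$ is the blow-up of $F_j\setminus\{P_j\}$ at $P_i$. Its scheme-theoretic intersection with $N$ is its exceptional curve, which is a line $\lambda$ in the fiber $N_{P_i}$. Let $\Pi_i$ be the strict transform of $N_{P_i}$ under the second blow-up. It is isomorphic to $N_{P_i}$.

Choose a smooth connected curve $B\subset F_i\setminus\{P_j\}$ through $P_i$, and a family of lines in $N|_B$ whose member over $P_i$ is different from $\lambda$. The total space of this family meets $\widetilde F_j$ in one reduced point. Its strict transform in $V$ is therefore its blow-up at that point, which is flat over $B$. The fiber over $P_i$ is the transverse union of a line in $\Pi_i$ and a line $\Gamma_j'$ in a fiber of the $\proj^2$-bundle over $\widetilde F_j$. The family of all such lines is connected and contains $\Gamma_j$.
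\end{proof}

\subsection{Creating a subscheme}
Put $W=V\times\proj^1$.

\begin{definition}
For closed subschemes $Z_1,\dots,Z_k$ of $V$, denote by $\langle Z_1,\dots,Z_k\rangle$ the connected component of $\hilbf(W)$ which contains $\coprod Z_a\times\{t_a\}$, where $t_1,\dots,t_k\in\proj^1$ are distinct.
\end{definition}

This component does not depend on the $t_a$ or on the order of the entries. It is unchanged if one entry is deformed in $V$ or an empty entry is deleted. The next Lemma is a form of the distraction technique of \cite{H1}.

\begin{lemma}\label{inclexcl}
With scheme-theoretic union and intersection,
$$\langle Z_1,Z_2,Z_3,\dots,Z_k\rangle=\langle Z_1\cup Z_2,Z_1\cap Z_2,Z_3,\dots,Z_k\rangle.$$
\end{lemma}
\begin{proof}
Keep $t_3,\dots,t_k$ fixed and nonzero. Let $z$ be the coordinate on $\proj^1$, and let $I_1,I_2$ be the ideals of $Z_1,Z_2$. For $t\neq0$, the ideal of $(Z_1\times\{0\})\sqcup(Z_2\times\{t\})$ contains $z(z-t)$. It contains $a+bz$ if and only if $a\in I_1$ and $a+tb\in I_2$. These ideals are obtained from one another by scaling $z$, so their flat limit at $t=0$ is generated by the terms of highest degree in $z$. The limit is thus
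$$(I_1\cap I_2)+(I_1+I_2)z+(z^2).$$
The pair $(Z_1\cup Z_2,Z_1\cap Z_2)$ gives the same limit.
\end{proof}

\begin{proposition}\label{create}
There are disjoint closed subschemes $Z,Z'\subset W$, with $Z'\neq\emptyset$, such that $Z$ and $Z\sqcup Z'$ lie in the same connected component of $\hilbf(W)$.
\end{proposition}
\begin{proof}
Write $p$ for a reduced point of $V$, and use exponents for repeated entries. The equalities below remain true when the same further entries are added to both sides. Lemmas \ref{degen} and \ref{inclexcl} give
$$\langle\Gamma_1,p\rangle=\langle\Gamma_2,\ell_1\rangle,\qquad\langle\Gamma_2,p\rangle=\langle\Gamma_1,\ell_2\rangle.$$
Let $\tau_i\subset\Pi_i$ be a union of three general lines. They meet in three points, so Lemma \ref{inclexcl} gives $\langle\ell_i^3\rangle=\langle\tau_i,p^3\rangle$. Therefore
$$\langle\Gamma_1,p^6\rangle=\langle\Gamma_1,\ell_1^3,\ell_2^3\rangle=\langle\Gamma_1,p^6,\tau_1,\tau_2\rangle.$$
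Place the nine entries on the right over distinct points of $\proj^1$. Let $Z$ be the union of the first seven and $Z'$ the union of the last two.
\end{proof}

\subsection{Vector bundles on the Hilbert functor}
We take
$$X=W\times\proj^1\times Y,$$
a smooth complete rational variety of dimension $10$. For $y\in Y$, let $\hat y=\Spec(\sO_{Y,y}/\mathfrak m_y^2)$. These subschemes form a flat family over $Y$.

Choose a connected open subspace of finite type $\sH\subset\hilbf(W)$ which contains $Z$ and $Z\sqcup Z'$. Define morphisms
$$\alpha:\sH^3\times Y^3\to\hilbf(X),\qquad\beta:\proj^1\times Y^4\to\hilbf(X)$$
by the flat families
\begin{align*}
\alpha(Z_1,Z_2,Z_3;y_1,y_2,y_3)&=\coprod_{j=1}^3Z_j\times\{j\}\times\hat y_j,\\
\beta(t;y_1,y_2,y_3,y_4)&=\Big(\coprod_{j=1}^3Z\times\{j\}\times\hat y_j\Big)\sqcup\big(Z'\times\{t\}\times\hat y_4\big).
\end{align*}
The last union is disjoint for every $t$, because $Z\cap Z'=\emptyset$. Let $U\subset\hilbf(X)$ be an open subspace of finite type which contains the images of $\alpha$ and $\beta$. Fix $o\in Y$ and define
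$$\iota:Y\to U,\qquad\iota(y)=\beta(0;o,o,o,y).$$
This morphism is injective on points, since $Z'\neq\emptyset$.

\begin{proposition}\label{hilbtriv}
For every vector bundle $\F$ on $U$, the bundle $\iota^*\F$ is trivial.
\end{proposition}
\begin{proof}
Let $\beta_t:Y^4\to U$ be the restriction of $\beta$ to $\{t\}\times Y^4$. The class
$$c=\ch_2(\beta_t^*\F)\in H^4(Y^4,\QQ)$$
does not depend on $t$. For $j=1,2,3$, let $\delta_j:Y^3\to Y^4$ send $(y_1,y_2,y_3)$ to $(y_1,y_2,y_3,y_j)$. Then $\beta_j\circ\delta_j$ is the restriction of $\alpha$ to the point of $\sH^3$ with $Z\sqcup Z'$ in position $j$ and $Z$ in the other two positions. Since $\sH^3$ is connected,
\begin{equation}\label{three}
\delta_1^*c=\delta_2^*c=\delta_3^*c.
\end{equation}

As $H^1(Y,\QQ)=0$, the K\"unneth decomposition of $c$ has the form
$$c=\sum_{i=1}^4u_i+\sum_{\{i,k\}}v_{ik}.$$
Here $u_i$ lies in the copy of $H^4(Y,\QQ)$ belonging to the $i$-th factor, and $v_{ik}$ lies in the copy of $H^2(Y,\QQ)^{\otimes2}$ belonging to a pair of distinct factors. Let $\{i,j,k\}=\{1,2,3\}$. The $\{j,k\}$-component of $\delta_i^*c$ is $v_{jk}$. The $\{j,k\}$-component of $\delta_j^*c$ is $v_{jk}+v_{4k}$, with the fourth factor renamed $j$. By (\ref{three}), $v_{4k}=0$ for $k=1,2,3$. The components of $\delta_1^*c$ and $\delta_2^*c$ belonging to the first factor alone are then $u_1+u_4$ and $u_1$. Hence $u_4=0$.

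But $u_4=\ch_2(\iota^*\F)$, so $\iota^*\F$ is trivial by Proposition \ref{key}.
\end{proof}

\subsection{Conclusion of the proof of \ref{main}}
For (i), let $I$ be the ideal of the point $\iota(o)$ of $U$. If $I$ were a quotient of a vector bundle, then by Proposition \ref{hilbtriv} the ideal $I\cdot\sO_Y$ would be generated by global sections. This ideal vanishes exactly at $o$, so it is nonzero and has no nonzero global section. Thus $U$ does not have the resolution property.

For (ii), consider the morphism $U\to\coh(X)$ sending a subscheme to its structure sheaf. Let $\U\subset\coh(X)$ be an open substack of finite type containing its image, and let $\kappa:Y\to\U$ be the composite with $\iota$. Suppose that $\U$ is a quotient stack. Then it carries a vector bundle $\F$ on whose geometric fibers the stabilizer groups act faithfully (\cite{EHKV}, Lemma 2.12). By Proposition \ref{hilbtriv}, $\kappa^*\F\simeq\sO_Y^{\oplus r}$ for some $r$.

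The group $1+\mathfrak m_y/\mathfrak m_y^2$ acts faithfully on the sheaf $\kappa(y)$, by multiplication on the summand $\sO_{Z'\times\{0\}\times\hat y}$ and trivially on the other summands. As $y$ varies, this is an action of the additive group of the vector bundle $\Omega_Y^1$. We obtain a homomorphism from this group scheme to $GL(\kappa^*\F)$ which is injective on every fiber. In characteristic zero, its differential
$$\Omega^1_Y\to\sEnd(\kappa^*\F)\simeq\sO_Y^{\oplus r^2}$$
is also injective on every fiber. Dualizing, we find that $T_Y$ is generated by global sections. This is impossible, since by Lemma \ref{flop} the variety $Y$ contains a curve with normal bundle $\sO(-1)^{\oplus2}$. \qed

\subsection{Proof of \ref{noemb}}
A stack $[\mathcal P/G]$ as in the statement has the resolution property by a theorem of Thomason (see \cite{To}, Theorem 2.1). This property passes to locally closed substacks, so the Corollary follows from Theorem \ref{main} (i). \qed

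\section{Finite flat covers}\label{pfcovers}

\subsection{Gluing}\label{gluing}
We recall the following facts from \cite{Fe}; see also (\cite{St}, Tag 0ECH). Let $W_1,W_2$ be proper schemes, $C\subset W_1$ a closed subscheme, and $C\to W_2$ a finite morphism. Assume that each fiber of $C\to W_2$ lies in an affine open subset of $W_1$. This is automatic if $W_1$ is projective, or if $C\to W_2$ is a closed immersion. Then the pushout $W_1\sqcup_CW_2$ is a proper scheme which contains $W_2$ as a closed subscheme. It receives a finite surjection from $W_1\sqcup W_2$, and it is reduced if $W_1$ and $W_2$ are. Vector bundles on $W_1$ and $W_2$, with an isomorphism between their pullbacks to $C$, glue to a vector bundle on the pushout. The same holds for Azumaya algebras.

Let $\nu:S\to Y$ be as in Proposition \ref{key}. Choose a finite morphism $g:S\to\proj^2$, and let $\varphi:\proj^2\to\proj^2$ be the morphism of degree $4$ which squares the coordinates.

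\begin{definition}\label{defT}
Let $T$ be the pushout of $S\times\proj^1$ and $Y\sqcup\proj^2$ along $S\times\{0,1,\infty\}$, where the three copies of $S$ are mapped by $\nu$, $g$ and $\varphi\circ g$ respectively.
\end{definition}

Thus $T$ is a reduced connected proper scheme of dimension $3$ which contains $Y$.

\begin{lemma}\label{Ttriv}
Every vector bundle on $T$ restricts to a trivial bundle on $Y$.
\end{lemma}
\begin{proof}
Let $\F$ be a vector bundle on $T$, and let $e$ be the degree of $\ch_2(\F|_{\proj^2})$. The degree of $\ch_2(\F)$ on $S\times\{t\}$ does not depend on $t$. Taking $t=0,1,\infty$ gives
$$\int_S\nu^*\ch_2(\F|_Y)=e\deg g=4e\deg g.$$
So this number is zero, and Proposition \ref{key} applies.
\end{proof}

\subsection{Covers of surfaces}

\begin{lemma}\label{constant}
Let $f:Z\to\proj^1$ be a finite flat cover such that $f_*\sO_Z$ is a trivial vector bundle. Then $Z\simeq\proj^1\times\Spec\Lambda$, where $\Lambda=H^0(Z,\sO_Z)$. If $\F$ is a vector bundle on $Z$ such that $f_*\F$ is trivial, then $s^*\F$ is trivial for every section $s$ of $f$.
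\end{lemma}
\begin{proof}
The evaluation map $\Lambda\otimes\sO_{\proj^1}\to f_*\sO_Z$ is an isomorphism of algebras. The evaluation map $H^0(Z,\F)\otimes\sO_{\proj^1}\to f_*\F$ is an isomorphism of modules over this algebra. Hence $\F$ is pulled back from $\Spec\Lambda$. Every morphism $\proj^1\to\Spec\Lambda$ factors through $\Spec\CC$, and the Lemma follows.
\end{proof}

\begin{lemma}\label{section}
Let $R$ be a smooth connected projective surface and $C\subset R$ a very ample divisor isomorphic to $\proj^1$. Let $f:Z\to R$ be a finite flat cover such that $(f_*\sO_Z)|_C$ is trivial. Then $f$ has a section.
\end{lemma}
\begin{proof}
Let $Z_1$ be an irreducible component of $Z$, with its reduced structure. By flatness it dominates $R$, say with degree $d$. Let $C'\in|C|$ be general. The trivial bundle on $\proj^1$ is rigid, so $(f_*\sO_Z)|_{C'}$ is trivial. By Lemma \ref{constant}, every irreducible component of $f^{-1}(C')$ maps bijectively to $C'$.

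On the other hand, the preimage of $C'$ in $Z_1$ is irreducible by Bertini's theorem (\cite{J}, Th\'eor\`eme 6.3), and it has $d$ points over a general point of $C'$. So $d=1$. The finite birational morphism $Z_1\to R$ is an isomorphism, because $R$ is normal.
\end{proof}

\subsection{Proof of \ref{covers}}
Let $R_1=\proj^1\times\proj^1$, with diagonal $C_1$. Let $R_2=\proj^2$, with a smooth conic $C_2$. Choose two disjoint lines in $\proj^3\setminus\bigcup L_i\subset Y$. Let $X$ be obtained from $T$ by attaching $R_1$ and $R_2$, identifying $C_1$ and $C_2$ with these lines. By Lemma \ref{Ttriv}, every vector bundle on $X$ is trivial on $C_1$ and on $C_2$.

The line bundle $\sO(1,-1)$ on $R_1$ is trivial on $C_1$. Glue it to the trivial line bundle on $T\cup R_2$ to obtain $\sL$. The Euler sequence shows that the tangent bundle $\Theta$ of $R_2$ restricts to $\sO_{\proj^1}(3)^{\oplus2}$ on $C_2$. So $\sEnd(\Theta)$ restricts to the constant algebra of $2\times2$ matrices on $C_2$. Glue it to the constant matrix algebra on $T\cup R_1$ to obtain $\cA$.

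Let $f:Z\to X$ be a finite flat cover. The vector bundle $f_*\sO_Z$ is trivial on $C_1$ and $C_2$. By Lemma \ref{section}, $f$ has sections $s_1$ over $R_1$ and $s_2$ over $R_2$.

An $m$-th root of $f^*\sL$ would pull back under $s_1$ to an $m$-th root of $\sO(1,-1)$. This proves (i).

For (ii), suppose that $f^*\cA\simeq\sEnd(\F)$ for a vector bundle $\F$ on $Z$. Then $\sEnd(s_2^*\F)\simeq\sEnd(\Theta)$ as algebras, so $s_2^*\F\simeq\Theta(k)$ for some integer $k$. This bundle has degree $6+4k\neq0$ on $C_2$. But $f_*\F$ is a vector bundle on $X$, so it is trivial on $C_2$. By Lemma \ref{constant}, $s_2^*\F$ is trivial on $C_2$, a contradiction. \qed

\subsection{Proof of \ref{stackcovers}}
Fix $m\geq2$, and let $\X\to X$ be the $\mu_m$-gerbe of $m$-th roots of $\sL$. This is a proper Deligne-Mumford stack. It equals $[M/\G_m]$, where $M$ is the $\G_m$-torsor associated to $\sL$ and $\G_m$ acts through its $m$-th power.

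Let $Z\to\X$ be a finite flat cover by an algebraic space. The composite $Z\to X$ is flat, surjective, proper and quasi-finite, so it is a finite flat cover. The pullback of $\sL$ to $Z$ has an $m$-th root, contrary to Theorem \ref{covers} (i).

For the last statement, let $\G_m$ act on $\proj^1$ in the standard way and consider $[(M\times\proj^1)/\G_m]$. This is a $\proj^1$-bundle over $\X$, with trivial stabilizers away from its two fixed sections. A finite flat cover of it by an algebraic space would restrict, over either section, to such a cover of $\X$. \qed

\section{Stable maps}\label{pfmaps}

\subsection{The target}
Choose a smooth plane cubic $E\subset\proj^3\setminus\bigcup L_i\subset Y$ and an origin on $E$. Let $B$ be the union of two copies $T_1,T_2$ of the scheme $T$ of Definition \ref{defT}, glued along $E$. Let $X$ be the union of $T_1\times E$ and $T_2\times E$, glued along $E\times E$ by
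$$(b,e)\mapsto(b,e+b).$$
By Section \ref{gluing}, $X$ is a reduced connected proper scheme of dimension $4$. It has a morphism $q:X\to B$, and $E$ acts on $X$ over $B$ by translation in the second coordinate.

Since $E$ is smooth, the identity map of $E\subset B$ extends, \'etale locally on $B$, to a morphism to $E$. Translating $T_2\times E$ by such an extension turns the gluing map into the identity. Hence $q$ is an $E$-torsor for the \'etale topology.

Fix an isogeny $\psi:E'\to E$ of degree $2$. Let $\cG\to B$ be the $\ZZ/2$-gerbe of liftings of $X$ to an $E'$-torsor. An object of $\cG$ over a $B$-scheme $B'$ is an $E'$-torsor $C\to B'$ with a $\psi$-equivariant map $C\to X\times_BB'$. This is a family of unpointed genus one stable maps to $X$.

\begin{lemma}\label{component}
The resulting morphism identifies $\cG$ with a connected component of $\K_{1,0}(X)$.
\end{lemma}
\begin{proof}
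Call a stable map \emph{vertical} if its composite with $q$ is constant. In a family of stable maps, the fibers near a vertical one are mapped into an affine open subset of $B$. Over such a neighborhood the map to $B$ factors through the base of the family. Verticality is also preserved by specialization, because $B$ is separated. So the vertical maps form an open and closed substack, which is the stack of stable maps to the fibers of $q$. The vertical maps of degree $2$ onto a fiber form an open and closed substack of this one.

\'Etale locally on $B$, the latter stack is $B\times\K_{1,0}(E,2)$. An unpointed genus one stable map to $E$ has smooth domain and is \'etale. Thus $\K_{1,0}(E,2)$ is the disjoint union of three copies of the classifying stack of $\ZZ/2$, one for each connected \'etale double cover of $E$. Translations preserve each copy. The copies belonging to $\psi$ therefore glue to an open and closed substack, and $\cG$ maps isomorphically onto it. Finally, $\cG$ is connected because $B$ is.
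\end{proof}

\subsection{Proof of \ref{maps}}
The gerbe $\cG$ is a proper Deligne-Mumford stack. By Lemma \ref{component}, it remains to show that it is not a quotient stack. If it were, it would carry a vector bundle with faithful stabilizer actions. Let $\F$ be the summand of this bundle on which $\ZZ/2$ acts by the sign character. It has some constant rank $r>0$.

The trivialization of $X$ over $T_i$ defines a section $s_i:T_i\to\cG$. By Lemma \ref{Ttriv}, both $s_1^*\F$ and $s_2^*\F$ are trivial on $E$. Over a point $b\in E$, an isomorphism from $s_1(b)$ to $s_2(b)$ is a translation of $E'$ lifting the translation of $E$ by $b$. So the $\ZZ/2$-torsor $\operatorname{Isom}(s_1|_E,s_2|_E)$ is $\psi:E'\to E$. Let $\eta$ be the associated line bundle of order $2$ on $E$. Then
$$\sO_E^{\oplus r}\simeq(s_2^*\F)|_E\simeq(s_1^*\F)|_E\otimes\eta\simeq\eta^{\oplus r}.$$
This is impossible, since $H^0(E,\eta)=0$. \qed

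\end{document}
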